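\documentclass[twocolumn,prb]{revtex4}
\usepackage{amsmath,amssymb}
\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\e{\varepsilon}
\def\cH{{\mathcal H}}
\def\cF{{\mathcal F}}
\def\KL{\mathrm{KL}}
\def\odd{\mathrm{odd}}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}

\title{A unique Gibbs state for the short-range Ising spin glass above the mean-field temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The nearest-neighbor Ising spin glass with symmetric couplings is shown to have almost surely a unique Gibbs state, in every dimension and magnetic field, whenever $\mu\,\E\tanh^2(J_{ij}/T)<1$. Here $\mu$ is the connective constant of the lattice. For $\pm J$ couplings this covers $T\ge1.41J$ on the square lattice, $T\ge 2.02J$ on the cubic lattice, and $T\ge\sqrt{z-1}\,J$ for coordination number $z$. Comparison with the ferromagnet requires $T$ of order $zJ$. The proof bounds point-to-set correlations by self-avoiding walks, and then uses a cut-and-glue argument to treat boundary conditions that depend on the couplings. The method also gives a self-consistent equation that bounds the glass order parameter at all temperatures, and a bound on equilibrium relaxation that is uniform in the volume.
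\end{abstract}
\maketitle

Fifty years after the Edwards-Anderson model was introduced \cite{EA}, the extent of its paramagnetic phase is still known mainly from approximations and simulations. For couplings $\pm J$ and coordination number $z$, the dimer mean-field theory of Dubi and Di Ventra \cite{DD} predicts a glass transition at $T_{\rm G}=zJ$ and complete freezing at $T_{\rm f}=J$. The Bethe lattice \cite{CCST} gives a glass transition at $(z-1)\tanh^2(J/T)=1$, that is, at $T\approx\sqrt z\,J$. The standard rigorous result is that the Gibbs state is unique above the Curie point of the ferromagnet with couplings $|J_{ij}|$ \cite{Newman}. To our knowledge, this and all other uniqueness criteria (see also Ref.~\onlinecite{other}) require $T$ of order $zJ$.

More is known when the boundary condition is chosen independently of the couplings. Fr\"ohlich and Zegarlinski \cite{FZ} proved this ``weak'' uniqueness at sufficiently high temperature, even for long-range interactions. Mean-square two-point functions were bounded in Refs.~\onlinecite{ABSY,Pei}. The closest result is Lemma 2.2 of Ref.~\onlinecite{LR}, which bounds the spin-glass susceptibility of long-range models under a mean-field condition by pinning one spin at a time. Such estimates do not exclude further Gibbs states. On a tree, for example, the $\pm J$ model is gauge equivalent to a ferromagnet, and it has many Gibbs states long before its spin-glass susceptibility diverges.

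Here we prove that on $\Z^D$ there are no further states. Let $T_*=J/\artanh(\mu^{-1/2})$, where $\mu\le z-1$ is the connective constant. We obtain the following. (i) On any graph, the correlation of one spin with an entire distant set of spins is bounded by a sum over self-avoiding walks. (ii) On $\Z^D$ the Gibbs state is almost surely unique for $T>T_*$. This is the main result (see Table~\ref{tab}). (iii) At every temperature the order parameter is bounded by the solution of a scalar self-consistent equation. (iv) Above $T_*$ there is neither an Almeida-Thouless transition nor dynamical arrest.

\begin{table}[b]
\caption{Temperatures in units of $J$ for the $\pm J$ model. The last column uses $\mu\le2.6792$, $4.7387$ and $6.8040$ \cite{PT}. The Curie points for $D=3,4$ are the accepted numerical values.}\label{tab}
\begin{ruledtabular}
\begin{tabular}{cccc}
$D$ & dimer $T_{\rm G}$ \cite{DD} & Curie bound \cite{Newman} & $T_*$ (this work)\\
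\hline
2 & 4 & 2.27 & $<1.41$\\
3 & 6 & 4.51 & $<2.02$\\
4 & 8 & 6.68 & $<2.48$\\
large & $z$ & $\sim z$ & $<\sqrt{z-1}$
\end{tabular}
\end{ruledtabular}
\end{table}

{\it Model and method of calculation - }
The Hamiltonian is
\begin{equation}
\cH=-\sum_{\langle ij\rangle}J_{ij}s_is_j-\sum_ih_is_i,\qquad s_i=\pm1 .\label{ham}
\end{equation}
The couplings are independent, and each has a law symmetric under $J_{ij}\to-J_{ij}$. The fields are arbitrary fixed numbers. Random fields independent of the couplings are covered by conditioning. We write $\E$ for the disorder average and $\langle\cdot\rangle$ for the thermal average. For a bond $e=ij$ we put $s_e=s_is_j$, $K_e=J_e/T$ and
\[
p_e=\E\tanh^2K_e .
\]

We will need arbitrary interactions outside a given region. Divide the sites of a finite graph into two sets $B$ and $A$, and let
\begin{equation}
P_\rho(s)\propto\rho(s_A)\exp\Big(\sum_{e\cap B\ne\emptyset}K_es_e+\sum_{i\in B}b_is_i\Big),\label{gen}
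\end{equation}
where $\rho$ is any positive function. We call the fields $b$ and the weights $\rho,\tilde\rho$ {\it admissible} if they are jointly independent of the couplings on the bonds meeting $B$. For $u\in B$ define
\begin{equation}
W(u,A)=\sum_{\gamma:u\to A}\ \prod_{e\in\gamma}p_e ,
\end{equation}
where $\gamma$ runs over the self-avoiding walks that start at $u$ and stop on first reaching $A$. For $u\in A$ put $W=1$.

\medskip\noindent{\bf Theorem 1.} {\it On every finite graph, for admissible $b,\rho,\tilde\rho$ and $u\in B$,}
\begin{subequations}
\begin{align}
\E\big(\langle s_us_x\rangle_\rho-\langle s_u\rangle_\rho\langle s_x\rangle_\rho\big)^2&\le W(u,\{x\}),\label{a}\\
\E\big\langle\big(\langle s_u|s_A\rangle-\langle s_u\rangle_\rho\big)^2\big\rangle_\rho&\le2W(u,A),\label{b}\\
\E\big(\langle s_u\rangle_\rho-\langle s_u\rangle_{\tilde\rho}\big)^2&\le4W(u,A).\label{c}
\end{align}
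\end{subequations}
{\it In the first line $A=\{x\}$.}\medskip

Equation~(\ref{a}) is an equality on trees in zero field. It is the spin-glass analog of Fisher's bound \cite{Fisher}, and a self-avoiding refinement of the estimate of Ref.~\onlinecite{LR}. Equations~(\ref{b}) and (\ref{c}) are the ones needed for uniqueness. Bounds like Eq.~(\ref{b}) were known on trees \cite{trees} and on the Nishimori line \cite{info}. The removal of one site at a time is also familiar from Weitz's recursion \cite{Weitz}.

The proof uses two elementary facts. The first is
\begin{equation}
|\tanh x-\tanh x'|\le2\tanh(|x-x'|/2).\label{tanh}
\end{equation}
For the second, let $F$ be a function of independent fair signs $\e_y$, with values in a Hilbert space. Put $F_\odd=[F(\e)-F(-\e)]/2$ and $\partial_yF=[F|_{\e_y=1}-F|_{\e_y=-1}]/2$. Then Enflo's inequality \cite{Enflo} states that
\begin{equation}
\E_\e\|F_\odd\|^2\le\sum_y\E_\e\|\partial_yF\|^2 .\label{enflo}
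\end{equation}
Indeed, if $F=\sum_I\hat F_I\prod_{y\in I}\e_y$, the left side is $\sum_{|I|\,\odd}\|\hat F_I\|^2$ and the right side is $\sum_I|I|\,\|\hat F_I\|^2$.

Write the couplings at $u$ as $K_{uy}=\e_y|K_{uy}|$, and condition on everything except these signs. Fixing $s_u=1$ gives the {\it cavity system}, in which $u$ is deleted and each neighbor $y$ receives the extra field $\e_y|K_{uy}|$. This system is again of the form (\ref{gen}), with admissible data. Fixing $s_u=-1$ gives the same system with $\e\to-\e$.

For each part of the theorem we will define a quantity $X(u)\in[0,1]$ and prove
\begin{equation}
\E_\e X(u)\le\sum_{y\sim u}\tanh^2K_{uy}\ \E_\e X'(y).\label{step}
\end{equation}
Here $X'(y)$ is the same quantity in the cavity system, and it will not depend on $K_{uy}$. Averaging gives $\E X(u)\le\sum_yp_{uy}\E X'(y)$. The walk sum $W$ obeys this recursion with equality, and $X\le1$ on $A$. Induction on $|B|$ then gives $\E X(u)\le W(u,A)$.

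For Eqs.~(\ref{a}) and (\ref{b}), let $P_\pm$ be the law of $s_A$ given $s_u=\pm1$, and take
\[
X(u)=\tfrac12\sum_{s_A}\big[P_+(s_A)^\kappa-P_-(s_A)^\kappa\big]^2
\]
with $\kappa=1$ and $\kappa=\frac12$, respectively. Apply Eq.~(\ref{enflo}) to the $\kappa$th power of the cavity law of $s_A$. This law equals $wP'_++(1-w)P'_-$, where $P'_\pm$ are the cavity laws given $s_y=\pm1$. The weight is $w=(1+\tanh H)/2$ with $H=a_y+\e_y|K_{uy}|$. Neither $a_y$ nor $P'_\pm$ depends on $K_{uy}$.

Thus Eq.~(\ref{step}) follows if, for $\alpha>\beta\ge0$ and $K\ge0$, the function $\phi(H)=[w\alpha^{1/\kappa}+(1-w)\beta^{1/\kappa}]^\kappa$ satisfies
\begin{equation}
|\phi(a+K)-\phi(a-K)|\le(\alpha-\beta)\tanh K .\label{mix}
\end{equation}
Put $\xi=(2\phi-\alpha-\beta)/(\alpha-\beta)\in(-1,1)$. For $\kappa=1$ we have $\xi=\tanh H$. For $\kappa=\frac12$, differentiation gives
\[
\frac{d\xi}{dH}=(1-\xi^2)\,\frac{(\phi+\alpha)(\phi+\beta)}{2(\alpha+\beta)\phi}\le1-\xi^2 ,
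\]
because $(\phi-\alpha)(\phi-\beta)\le0$. In both cases $\artanh\xi$ is 1-Lipschitz in $H$, so Eq.~(\ref{tanh}) gives Eq.~(\ref{mix}).

For $\kappa=1$ and $A=\{x\}$, the squared covariance is $(1-\langle s_u\rangle^2)^2X(u)$, which proves Eq.~(\ref{a}). For $\kappa=\frac12$, let $v$ be the probability of $s_u=1$. The variance in Eq.~(\ref{b}) is
\[
4v^2(1-v)^2\sum_{s_A}\frac{(P_+-P_-)^2}{vP_++(1-v)P_-}.
\]
By the Cauchy-Schwarz inequality the denominator is at least $v(1-v)(\sqrt{P_+}+\sqrt{P_-})^2$. The variance is therefore at most $8v(1-v)X(u)\le2X(u)$, which proves Eq.~(\ref{b}).

For Eq.~(\ref{c}), write the two magnetizations as $\tanh H_u$ and $\tanh\tilde H_u$. Put $\delta_u=(H_u-\tilde H_u)/2$ and $X(u)=\tanh^2\delta_u$. If $Z(\e)$ and $\tilde Z(\e)$ are the cavity partition functions, then $H_u=b_u+(\ln Z)_\odd$. Hence $\delta_u=\Gamma_\odd$ with $\Gamma=\frac12\ln(Z/\tilde Z)$. Moreover $\partial_y\ln Z=f(a_y)$, where
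\begin{equation}
f(a)=\artanh\big(\tanh|K_{uy}|\,\tanh a\big).\label{f}
\end{equation}
The derivative $f'$ is even and decreases with $|a|$. Its integral over an interval of given length is thus largest when the interval is centered, and so
\begin{equation}
|\partial_y\Gamma|=\tfrac12|f(a_y)-f(\tilde a_y)|\le f(|\delta'_y|),\label{dgamma}
\end{equation}
where $\delta'_y=(a_y-\tilde a_y)/2$. The Fourier transform of $\cosh^{-2}x$ gives
\[
\tanh^2x=\int_{-\infty}^\infty\sin^2(kx/2)\,\frac{k\,dk}{\sinh(\pi k/2)} .
\]
Apply Eq.~(\ref{enflo}) to $F=e^{ik\Gamma/2}$ and integrate against this positive measure. The result is
\[
\E_\e\tanh^2\Gamma_\odd\le\sum_y\E_\e\tanh^2\partial_y\Gamma ,
\]
which with Eq.~(\ref{dgamma}) is Eq.~(\ref{step}). Equation~(\ref{tanh}) now gives Eq.~(\ref{c}). $\square$

We need a version of the theorem for several spins. Let $\|P-Q\|_S$ be the total variation distance between the marginals of $P$ and $Q$ on $S\subset B$. Then
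\begin{multline}
\E\big\langle\|P(\cdot|s_A)-P_{\tilde\rho}\|_S\big\rangle_\rho\\
\le2^{|S|+1}\max_{u\in S}W(u,A)^{1/2}.\label{sets}
\end{multline}
To see this, enumerate $S$ and couple the spins in order. For any $P$ and $Q$ this gives
\[
\|P-Q\|_S\le\tfrac12\sum_i\sum_\zeta P(\zeta)\,\big|\langle s_i|\zeta\rangle_P-\langle s_i|\zeta\rangle_Q\big| ,
\]
where $\zeta$ runs over the values of the first $i-1$ spins. Take $P=P(\cdot|s_A)$ and $Q=P_{\tilde\rho}$, average over $s_A$, and use $P_\rho(s_A)P(\zeta|s_A)\le P_\rho(s_A|\zeta)$. For each fixed $\zeta$ the pinned system is admissible. By Eqs.~(\ref{b}) and (\ref{c}), each of the fewer than $2^{|S|}$ terms has mean at most $(\sqrt2+2)W^{1/2}$. This proves Eq.~(\ref{sets}).

By convexity the same bound holds for $\E\|P_\rho-P_{\tilde\rho}\|_S$. By continuity $\tilde\rho$ may also be concentrated on one fixed configuration.

{\it The glass transition - }
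From now on the lattice is $\Z^D$, $z=2D$, and the couplings are identically distributed, with $p_e=p$. If $c_k$ counts the $k$-step self-avoiding walks from the origin, then $\mu=\lim c_k^{1/k}$. When $\mu p<1$ and $u$ is at distance at least $\ell$ from $A$,
\begin{equation}
W(u,A)\le\sum_{k\ge\ell}c_kp^k\le Ce^{-c\ell}\label{decay}
\end{equation}
in every subgraph of $\Z^D$.

Let $\Lambda_r=[-r,r]^D\cap\Z^D$. Denote by $P_r$ the Gibbs measure on $\Lambda_r$ with free boundary, and by $P_L^\tau$ the measure on $\Lambda_L$ with boundary spins $\tau$. We write $P(g)$ for the mean of $g$ under $P$.

\medskip\noindent{\bf Theorem 2.} {\it Let the couplings be symmetric with all exponential moments finite, for example $\pm J$ or Gaussian. If $\mu p<1$, then for every $k$, uniformly in the fields,}
\begin{equation}
\E\max_{\tau,\tau'}\|P_L^\tau-P_L^{\tau'}\|_{\Lambda_{L/8}}\le C_kL^{-k}.\label{main}
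\end{equation}
{\it In particular, the infinite-volume Gibbs state is almost surely unique.}\medskip

The maximum in Eq.~(\ref{main}) is inside the disorder average. The worst $\tau$ depends on the couplings, so Theorem 1 does not apply to it. Instead we show that a boundary condition can be felt inside a cube only by creating local defects on the surface of that cube, and that every defect costs relative entropy. The proof has five steps.

Let $L$ be large and $n=\lceil\ln^2L\rceil$. We work on the event $\Omega$ that $|K_e|\le\ln L$ for every bond in $\Lambda_L$. Its complement has probability $O(L^{-k})$ for every $k$. Call $Y\ge0$ {\it negligible} if $\E[Y1_\Omega]=O(L^{-k})$ for every $k$, uniformly in the fields and in the indices on which $Y$ depends. This property is preserved by square roots, by multiplication by powers of $L$, and by sums of polynomially many terms. We always apply Eq.~(\ref{sets}) without conditioning on $\Omega$.

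{\it Step 1: cutting and gluing.} Fix an integer $r\in[L/4,L/2]$. Let $E_r$ be the set of bonds $e$ with exactly one end, $x_e$, in $\Lambda_r$, and let $B_e=x_e+\Lambda_n$. Sort these bonds into classes according to $x_e$ modulo $2n+2$ and the direction of $e$ from $x_e$. List them class by class as $e_1,\dots,e_m$.

Let $K^t$ be the couplings with $e_1,\dots,e_t$ set to zero. For $e=e_t$, let $Z_e(K;s)$ be the partition function of $B_e$ with couplings $K$ and boundary spins $s$. Define
\[
w_e(s)=\ln\frac{Z_e(K^{t-1};s)}{Z_e(K^t;s)},\quad\omega_e(s)=|w_e(s)-w_e(+)|,
\]
where $+$ is the all-plus configuration. Note that $\omega_e\le2|K_e|\le2\ln L$.

Starting from a configuration $s$ on $\Lambda_L$, perform three operations.

{\it Cut:} for $t=1,\dots,m$, resample $B_{e_t}$ from its conditional Gibbs law with couplings $K^t$.

{\it Swap:} replace the spins of $\Lambda_r$ by an independent sample $s'$ from $P_r$.

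{\it Glue:} for $t=m,\dots,1$, resample $B_{e_t}$ with couplings $K^{t-1}$.

Each bond $e$ is treated twice. Let $g_e(s,s')\le4\ln L$ be the expected sum of the values of $\omega_e$ at these two moments, given $s$ and $s'$. It does not depend on $\tau$. (Local resampling circuits are used to prepare Gibbs states in Ref.~\onlinecite{BK}.)

Within one class, no update reads a spin that another update writes. A class therefore moves information by at most $2n+1$ in each coordinate, and there are at most $2D(2n+2)^D$ classes. Hence $g_e$ depends only on the spins and couplings in $S_e=x_e+\Lambda_R$, for some integer $R$ with $n<R=O(n^{D+1})$.

Let $I_r^\tau$ be the relative entropy $\KL$ of the marginal of $P_L^\tau$ on $\Lambda_{r-R}$ with respect to that of $P_r$. We claim that for every $\tau$
\begin{equation}
I_r^\tau\le\sum_{e\in E_r}(P_L^\tau\otimes P_r)(g_e).\label{surgery}
\end{equation}
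Start the process from $P_L^\tau$, and follow the free energy of the current law $\pi$,
\[
\cF(\pi)=\sum_s\pi(s)\big[\ln\pi(s)+\cH(s)/T\big],
\]
where $\cH$ has the current couplings $K$ and the boundary condition $\tau$. By the chain rule for entropy, $\cF$ is a sum of three terms. The first involves only the marginal outside $B_e$ and the bonds not meeting $B_e$. The second is $-\pi(\ln Z_e(K;\cdot))$. The third is the mean relative entropy of the conditional law in $B_e$ with respect to the conditional Gibbs law.

Resampling preserves the first term and sets the third to zero. Thus a cutting step raises $\cF$ by at most $\pi(w_e)$, and a gluing step by at most $-\pi(w_e)$. The constants $w_e(+)$ cancel between the two. The total increase is therefore at most the right side of Eq.~(\ref{surgery}).

At the swap, $\Lambda_r$ is decoupled from its exterior. The same decomposition shows that $\cF$ drops by the mean of $\KL(\pi(\cdot|\text{exterior})\,\|\,P_r)$. The spins in $\Lambda_{r-R}$ have not yet been touched. By convexity and monotonicity of relative entropy, the drop is at least $I_r^\tau$.

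At the end the couplings are restored. Since $P_L^\tau$ minimizes $\cF$, the net change is nonnegative. This proves Eq.~(\ref{surgery}).

{\it Step 2: the cost is negligible for a free boundary.} Let $P^{(t)}$ be the free measure on $\Lambda_L$ with couplings $K^t$, and let $e=e_t$. Then $e^{w_e(s)}$ is the mean of $e^{K_es_e}$ in the block $B_e$, with couplings $K^t$ and boundary $s$. Hence $\omega_e(s)$ is at most $e^{2|K_e|}\le L^2$ times the total variation distance between the laws of the two end spins of $e$ under the boundaries $s$ and $+$.

Equations~(\ref{sets}) and (\ref{decay}), with $B=B_e$, show that $P^{(t)}(\omega_e)$ is negligible. So is $P^{(t-1)}(\omega_e)$, because $P^{(t-1)}\le L^2P^{(t)}$.

The marginals of $P^{(t-1)}$ and $P^{(t)}$ outside $B_e$ have a ratio proportional to $e^{w_e}$. The sum of their two relative entropies is therefore
\[
P^{(t-1)}(w_e)-P^{(t)}(w_e)\le P^{(t-1)}(\omega_e)+P^{(t)}(\omega_e).
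\]
By Pinsker's inequality their total variation distance is negligible. Up to such an error, a cutting step maps $P^{(t-1)}$ to $P^{(t)}$, and a gluing step maps it back. The swap preserves $P^{(m)}$ exactly.

Markov kernels contract total variation, so these errors at most add. The process started from $P_L$ thus stays within a negligible distance of the current $P^{(t)}$. It follows that $(P_L\otimes P_r)(g_e)$ is negligible.

{\it Step 3: localization.} The law of $s'$ depends on distant couplings, and we now remove this dependence. Put $R'=R^{D+1}$ and $U_e=x_e+\Lambda_{R'}$. Let $\varphi_e(s)$ be the mean of $g_e(s,s')$ when $s'$ is drawn from the free measure on $U_e\cap\Lambda_r$. Then $0\le\varphi_e\le4\ln L$, and $\varphi_e$ depends only on the spins in $S_e$ and the couplings in $U_e$.

The factor $2^{|S_e|}e^{-c(R'-R)/2}$ is negligible. By Eqs.~(\ref{sets}) and (\ref{decay}), the old and new laws of $s'$ are therefore at negligible distance on $S_e\cap\Lambda_r$. Hence $P_L(\varphi_e)$ is negligible, and Eq.~(\ref{surgery}) becomes
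\begin{equation}
I_r^\tau\le\sum_{e\in E_r}P_L^\tau(\varphi_e)+\eta_1 ,\label{defects}
\end{equation}
with $\eta_1$ negligible and independent of $\tau$ and $r$.

{\it Step 4: defects cost entropy.} Define
\[
\Psi_r=\sum_{L/4\le j\le r-3R'}\ \sum_{e\in E_j}\varphi_e ,
\]
which depends only on spins in $\Lambda_{r-R}$. Put $N=8D(4R'+1)^D\ln L$, and consider the tilted measure $\hat P\propto e^{\Psi_r/N}P_r$.

Fix a bond $e$ in this sum. Delete from $\Psi_r$ all terms $\varphi_{e'}$ with $U_{e'}\cap U_e\ne\emptyset$, and call the resulting tilted measure $\hat P_e$. The deleted terms add up to a number in $[0,N]$, so $\hat P\le3\hat P_e$.

The remaining terms involve neither the spins in $U_e$ nor the couplings that meet $U_e$. On $U_e$ and its outer boundary, both $\hat P_e$ and $P_L$ are thus of the form (\ref{gen}), with $B=U_e$ and {\it admissible} weights. This is where the freedom to choose $\rho$ is needed. Equation~(\ref{sets}) shows that $\|\hat P_e-P_L\|_{S_e}$ is negligible. Hence so are $\hat P_e(\varphi_e)$, $\hat P(\varphi_e)$ and $\hat P(\Psi_r)$.

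Convexity of $\lambda\mapsto\ln P_r(e^{\lambda\Psi_r})$ gives $N\ln P_r(e^{\Psi_r/N})\le\hat P(\Psi_r)$. Now apply the entropy inequality $Q(g)\le\KL(Q\|P)+\ln P(e^g)$ on $\Lambda_{r-R}$, with $g=\Psi_r/N$. For all $\tau$ at once it yields
\begin{equation}
P_L^\tau(\Psi_r)\le NI_r^\tau+\hat P(\Psi_r).\label{cost}
\end{equation}

{\it Step 5: iteration.} We finish with the hole-filling trick of elliptic regularity theory \cite{Widman}. Let $\Sigma_r=\sum_{L/4\le j\le r}I_j^\tau$. Summing Eq.~(\ref{defects}) over the surfaces and using Eq.~(\ref{cost}), we get
\[
\Sigma_{r-3R'}\le NI_r^\tau+\eta\le N(\Sigma_r-\Sigma_{r-3R'})+\eta ,
\]
with $\eta$ negligible and independent of $\tau$ and $r$. Equivalently,
\begin{equation}
\Sigma_{r-3R'}-\eta\le\frac N{N+1}\,(\Sigma_r-\eta).
\end{equation}
Start at $r=\lfloor L/2\rfloor$, where Eq.~(\ref{surgery}) gives $\Sigma_r\le CL^D\ln L$. We can iterate at least $L/(13R')$ times without passing $r_0=\lceil L/4\rceil$. Therefore
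\[
\max_\tau I_{r_0}^\tau\le\eta+CL^D\ln L\ e^{-L/[13R'(N+1)]}.
\]
Both $N$ and $R'$ are bounded by powers of $\ln L$, so the right side is negligible. By Pinsker's inequality, so is $\max_\tau\|P_L^\tau-P_{r_0}\|_{\Lambda_{L/8}}$. This proves Eq.~(\ref{main}).

Every Gibbs state restricts on $\Lambda_L$ to a mixture of the $P_L^\tau$. Uniqueness then follows from the Borel-Cantelli lemma. $\square$

In zero field the unique state is invariant under a global spin flip, so every local magnetization vanishes. By Eqs.~(\ref{a}) and (\ref{decay}), the mean-square correlations in this state decay exponentially. Any glass transition of the $\pm J$ model therefore satisfies
\begin{equation}
T_{\rm G}\le T_*<\sqrt{z-1}\,J .
\end{equation}
In particular, the transition at $zJ$ found in the dimer approximation is absent from the Hamiltonian (\ref{ham}).

{\it The freezing transition - }
The cavity step remains useful below $T_*$. Take $\pm J$ couplings and a uniform field $h$. Let $b=h/T$, and let $f$ be given by Eq.~(\ref{f}) with $|K_{uy}|=J/T$.

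\medskip\noindent{\bf Theorem 3.} {\it Let $Q$ be the largest solution of}
\begin{equation}
Q=b^2+(z-1)f(\sqrt Q)^2 .\label{self}
\end{equation}
{\it At every $T>0$, for boundary spins chosen independently of the couplings, $q=\limsup_{L\to\infty}\E\langle s_0\rangle^2$ satisfies}
\begin{equation}
q\le\tanh^2\sqrt{b^2+zf(\sqrt Q)^2}.\label{qbound}
\end{equation}

This is a spin-glass counterpart of the mean-field bound on the magnetization of a ferromagnet \cite{Thompson}. To prove it, compare the system with the one in which the field and the boundary spins are reversed. Then $\delta_0=H_0$. Let $A$ be the outermost layer of the box.

The fields of the two systems differ by $2b$ at every site of $B$, and this remains true in the cavity systems. Hence $\delta_u=b+\Gamma_\odd$. Since $\Gamma_\odd$ has mean zero, Eqs.~(\ref{enflo}) and (\ref{dgamma}) give
\[
\E\delta_u^2\le b^2+\sum_{y\sim u}\E f(\delta'_y)^2\le b^2+\sum_{y\sim u}f\Big(\sqrt{\E\delta_y'^2}\Big)^2 .
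\]
The last step is Jensen's inequality. It applies because the derivative of $f(\sqrt x)^2$ is $f'(a)f(a)/a$ at $a=\sqrt x$, which is decreasing.

After the first step every sum has at most $z-1$ terms. Start at the boundary from the trivial bound $|f|\le J/T$. The iterates of the increasing map in Eq.~(\ref{self}) then decrease to $Q$, so $\limsup\E H_0^2\le b^2+zf(\sqrt Q)^2$. The concavity of $\tanh^2\sqrt x$ gives Eq.~(\ref{qbound}). $\square$

At $h=0$ the bound vanishes for $(z-1)\tanh^2(J/T)\le1$, and it never exceeds $\tanh^2(\sqrt z\,J/T)$. At the proposed freezing point $T=J$ on the square lattice it gives $q<0.93$, whereas the dimer approximation gives $q=1$. The elementary bound $\tanh^2(zJ/T)$ is about $0.999$ there.

{\it Effect of magnetic field - }
Theorem 2 holds in every field. If an Almeida-Thouless line \cite{AT} exists, it therefore lies entirely in the region $T\le T_*$.

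For the susceptibility $\chi=\sum_x\E(\langle s_0s_x\rangle-\langle s_0\rangle\langle s_x\rangle)^2$, a uniform field gives a further gain. Consider $\pm J$ couplings with free boundary, and put $K=J/T$. In the proof of Eq.~(\ref{a}), the factor $\tanh K$ was an upper bound for $\Delta(a_y)$, where
\[
\Delta(a)=\tfrac12[\tanh(a+K)-\tanh(a-K)]
\]
is even and decreases with $|a|$.

By gauge invariance, $\chi$ is unchanged if the field at each site is multiplied by an independent fair sign. The two choices of sign at $y$ give values of $a_y$ that differ by $2|b|$, so one of them has $|a_y|\ge|b|$. Also, $X'(y)$ does not depend on this sign. Averaging over it at each step replaces $p$ by
\begin{equation}
p_h=\tfrac12\big[\tanh^2(J/T)+\Delta(h/T)^2\big].
\end{equation}
Thus $\chi\le\sum_kc_kp_h^k$ is bounded uniformly in the volume whenever $\mu p_h<1$.

In high dimension the scale $\sqrt z\,J$ is the natural limit of the method. Take Gaussian couplings of variance $J^2$ and fix $t=zJ^2/T^2$. For $t<1$, Eq.~(\ref{a}) gives $\chi\le1/(1-t)$ in every dimension and field. Aronow, Lopatto, Marinari and Parisi \cite{ALMP} consider a Gaussian random field. They prove that $\chi$ grows faster than any power of $D$ wherever the mean-field Almeida-Thouless instability condition holds, and for $t>1$ it holds in weak fields. A bound on $\chi$ that is uniform in the dimension and the field thus cannot extend past $t=1$.

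{\it Relaxation times - }
Point-to-set correlations control equilibrium dynamics, as shown by Montanari and Semerjian \cite{MS}. We combine their idea with Eq.~(\ref{b}). Consider rate-one heat-bath dynamics for the $\pm J$ model in $\Lambda_L$, with free boundary, a fixed uniform field and $T>T_*$. Let $\mathcal L$ be its generator and $\mathcal E$ its Dirichlet form, and let $G(t)=\langle s_0(0)s_0(t)\rangle-\langle s_0\rangle^2$.

Take $A=\Lambda_L\setminus\Lambda_\ell$, $g=\langle s_0|s_A\rangle$ and $v=s_0-g$. Then $G(t)\le2\langle ve^{t\mathcal L}v\rangle+2\,\mathrm{Var}\,g$. Given $s_A$, the measure is within a factor $e^{O(\ell^D)}$ of the uniform one, and the flip rates are bounded below. Comparison with independent spins gives, for every function $\psi$,
\[
\langle v\psi\rangle^2\le\langle\mathrm{Var}(\psi|s_A)\rangle\le e^{C\ell^D}\mathcal E(\psi).
\]
For $\psi=e^{t\mathcal L}v$ the spectral theorem gives $\mathcal E(\psi)\le1/t$. Equations~(\ref{b}) and (\ref{decay}) bound $\E\,\mathrm{Var}\,g$. Choosing $\ell=\lfloor(\ln t/2C)^{1/D}\rfloor$, we obtain for $t\ge1$
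\begin{equation}
\E\,G(t)\le C'\exp\big[-c'(\ln t)^{1/D}\big]
\end{equation}
uniformly in $L$. We do not expect this rate to be optimal. It shows that the time needed for $\E\,G$ to fall below any fixed level stays bounded as $L\to\infty$.

\vskip 0.5truecm\noindent{\bf Summary}. --
We have proved that the short-range Ising spin glass has a unique Gibbs state whenever $\mu\,\E\tanh^2(J_{ij}/T)<1$, in any dimension and field. This lowers the rigorous uniqueness temperature from order $zJ$ to below $\sqrt z\,J$, and from $4.51J$ to $2.02J$ for the three-dimensional $\pm J$ model. We have also bounded the order parameter at all temperatures, and the relaxation of a spin above $T_*$.

These are upper bounds. They do not establish a transition at lower temperature, and simulations place the three-dimensional transition near $1.10J$ \cite{Janus}. The proof of Theorem 2 uses the temperature only through the exponential decay in Eq.~(\ref{sets}). Any improvement of Eqs.~(\ref{b}) and (\ref{c}) that accounts for frustrated loops would therefore enlarge the uniqueness region directly.

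\end{document}
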